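# Sharp stability of the isoperimetric inequalities for killed Brownian motion and Lévy processes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be any Lévy process in $\mathbb R^n$, $n\ge2$, with symmetric decreasing transition densities. We prove that, at every fixed time, the deficit in the rearrangement inequality for the process killed outside $D$ controls the square of the Fraenkel asymmetry of $D$, uniformly in the initial and final data. For bounded densities we prove the same for Luttinger's heat trace inequality. Quadratic stability follows for survival probabilities, heat content, all moments of the exit time, all $L^p$ norms of the expected lifetime, and the principal eigenvalue. The fixed-time results are new even for Brownian motion. The proof uses no second variation, regularity theory, extension problem or quantitative isoperimetric inequality.

## 1. Introduction

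Throughout, $n\ge2$ and $B_r$ is the open ball of radius $r$ about $0$. A star denotes symmetric decreasing rearrangement, and
$$A(D)=\inf_{x}\frac{|D\triangle(x+D^*)|}{|D|}$$
is the Fraenkel asymmetry. We call a Lévy process $X$ *admissible* if $\mathbb E e^{i\xi\cdot X_t}=e^{-t\psi(\xi)}$ with
$$\psi(\xi)=\sigma|\xi|^2+\int(1-\cos\xi\cdot z)\,\nu(z)\,dz,$$
where $\sigma\ge0$, the Lévy density $\nu$ is symmetric decreasing (radial and nonincreasing), and either $\sigma>0$ or $\int\nu=\infty$. Equivalently, each $X_t$ has a symmetric decreasing density $p_t$ ([W], [S, §27]). Examples are Brownian motion, the stable, relativistic, geometric stable and truncated stable processes, and independent sums of these.

For an open set $D$ of finite measure, let $\tau_D$ be the exit time and put
$$P_t^Dg(x)=\mathbb E^x[g(X_t);\tau_D>t],\qquad G_D=\int_0^\infty P_t^D\,dt,\qquad u_D(x)=\mathbb E^x\tau_D .$$
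The principal eigenvalue $\lambda(D)$ is given by $\|P_t^D\|_{2\to2}=e^{-t\lambda(D)}$. For $f,g\ge0$ on $D$ one has the classical inequalities [L, BLL, BM]
$$\langle f,P_t^Dg\rangle\le\langle f^*,P_t^{D^*}g^*\rangle,\qquad \operatorname{Tr}P_t^D\le\operatorname{Tr}P_t^{D^*}.\tag{1.1}$$
The first contains the Faber–Krahn and Saint-Venant inequalities, Talenti's $L^p$ comparison, and the isoperimetric inequalities for exit times.

### Previous results

Sharp stability with respect to $D$ was known for certain elliptic consequences of (1.1).

* **The Laplacian.** Brasco, De Philippis and Velichkov [BDV] proved that the Faber–Krahn and Saint-Venant deficits control $A(D)^2$. Guerra, Machado and Ramos [GMR] obtained a computable constant. Kim [K] proved stability for $\|u_D\|_p$ with exponent $2+p$ (exponent $3$ for $p=\infty$). Acampora, Lamboley and Mazari-Fouquer [ALM] lowered this to $2$, allowed bounded sources, and also controlled the asymmetry of the source.
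* **The fractional Laplacian.** After the non-sharp results of [BCV] and [K], Goldman, Novaga and Ruffini [GNR] obtained the exponent $2$ for $\lambda(D)$ and $\|u_D\|_1$, using the Caffarelli–Silvestre extension.

There is also a parabolic stability result for sources in a fixed ball [M]. Kim [K, §4] asked for quantitative versions of the inequalities for the survival probability and the moments of $\tau_D$, even for Brownian motion, and for the stable analogues of his theorems. We answer these questions by proving stability of (1.1) itself.

### Results

Fix an admissible $X$ and a ball $B$ centred at $0$. Below, $D$ is any open set with $|D|=|B|$. The constants are positive and depend only on $X$, $|B|$ and their subscripts.

**Theorem 1.** *For every $t>0$ and all nonnegative $f,g\in L^1(D)$,*
$$\langle f,P_t^Dg\rangle+c_t\,A(D)^2\,\|f\|_1\|g\|_1\le\langle f^*,P_t^Bg^*\rangle .$$
*The constant can be chosen uniformly for $t$ in compact subsets of $(0,\infty)$.*

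**Theorem 2.** *If all the densities $p_t$ are bounded, then for every $t>0$,*
$$\operatorname{Tr}P_t^D+c_t\,A(D)^2\le\operatorname{Tr}P_t^B .$$

**Corollary 3.**

(a) *For all $t>0$ and $x\in D$, $\ \mathbb P^x(\tau_D>t)\le\mathbb P^0(\tau_B>t)-c_tA(D)^2$. The heat content satisfies $\int_DP_t^D1\le\int_BP_t^B1-c_tA(D)^2$.*

(b) *For all $p>0$ and $x\in D$, $\ \mathbb E^x\tau_D^p\le\mathbb E^0\tau_B^p-c_pA(D)^2$.*

(c) *$\lambda(D)\ge\lambda(B)+cA(D)^2$.*

(d) *For $1\le p\le\infty$ and $0\le f\in L^1(D)$, with $c$ independent of $p$ and $f$,*
$$\big\|G_Df+cA(D)^2\|f\|_1\big\|_{L^p(D)}\le\|G_Bf^*\|_p,\qquad \|u_D\|_p\le(1-cA(D)^2)\|u_B\|_p .$$

(e) *If $p_1$ is bounded and $t\ge1$, then $\langle f,P_t^Dg\rangle\le e^{-ctA(D)^2}\langle f^*,P_t^Bg^*\rangle$ for all $f,g\ge0$. In particular $\mathbb P^x(\tau_D>t)\le e^{-ctA(D)^2}\,\mathbb P^0(\tau_B>t)$.*

The exponent $2$ in Theorems 1 and 2 and in (c) is optimal for every subordinate Brownian motion in our class, and for every admissible process if $n\ge3$ (Section 8). Compound Poisson processes cannot be included in general: if $\nu=1_{B_R}$, all sets of a given volume and diameter less than $R$ have the same survival probability.

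To our knowledge, Theorems 1 and 2, parts (a) and (e), and part (b) for $p\neq1$ are new even for Brownian motion. Parts (c) and (d) are new outside the cases listed above, and our proof does not use those cases. Our constants are not explicit, and we do not estimate the asymmetry of $f$ and $g$.

### Method

Reflect $D$ in the boundary of a half-space $H$ to get $\tilde D$, and put
$$E_1=H\cap D\setminus\tilde D,\qquad E_2=H\cap\tilde D\setminus D .\tag{1.2}$$
Polarizing $D$ gains the paths in $H\cap(D\cup\tilde D)$ that visit both $E_1$ and $E_2$. For a suitable $H$, both sets have measure of order $A(D)$. So the gain should be a *product of two first-order quantities*, and this is where the square comes from.

The difficulty is that $D$ is arbitrary, so the paths that visit $E_i$ might almost all be killed. We rule this out by studying the point $Z$ of the path farthest from the origin. If $D$ is nearly optimal, the events "the path lies in $D$" and "$Z\in D$" differ by a set of measure $o(A(D))$.

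Polarization of path integrals is used in [BS], and the expansion in Lemma 5 is that of Fortuin and Kasteleyn for the Ising model. Splitting a walk at an extremum is classical in fluctuation theory. The idea of passing from local to global stability by stopping a symmetrization process is taken from Christ [C].

## 2. A discrete statement

Admissibility is preserved by rescaling space and time. So we take $B=B_1$ and work first at time $6$.

### Standard facts

For an open half-space $H$, let $\tilde x$ be the reflection of $x$ in $\partial H$, and let $h(x)=\operatorname{dist}(x,\mathbb R^n\setminus H)$. The polarization $f^H$ equals $\max(f(x),f(\tilde x))$ on $H$ and $\min(f(x),f(\tilde x))$ off $H$. Sets are polarized through their indicators. Polarization preserves distributions and is an $L^1$ contraction. We use three results.

* **Rearrangement** [BLL]. If $f_j\ge0$ and $a_{ji}\in\mathbb R$, then $\int\prod_jf_j(\sum_ia_{ji}x_i)\,dx_1\cdots dx_l$ does not decrease when each $f_j$ is replaced by $f_j^*$.
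* **Approximation** [V]. If $0\le f\in L^1$, there are open half-spaces $H_j\ni0$ with $f^{H_1\cdots H_j}\to f^*$ in $L^1$.
* **Sparre Andersen's theorem** [F, XII.7]. A real random walk from $0$ with symmetric continuous step distribution is negative at steps $1,\dots,j$ with probability $\pi_j=\binom{2j}{j}4^{-j}\le(j+1)^{-1/2}$.

Products and convolutions of symmetric decreasing functions are symmetric decreasing. If $0\le\phi\le1$ and $s\ge s_0>0$, then $\|p_s*\phi\|_\infty\le\|(p_{s_0}-L)_+\|_1+L\|\phi\|_1$ for every $L$. Hence
$$\sup_{s\ge s_0}\|p_s*\phi\|_\infty\to0\quad\text{as }\|\phi\|_1\to0 .\tag{2.1}$$

### Paths and configurations

Let $N$ be a power of $2$ and $k=p_{1/N}$. A *path of duration $s$* is a family $\gamma=(\gamma_u)$ of points of $\mathbb R^n$ indexed by $u\in[0,s]\cap N^{-1}\mathbb Z$, where $sN$ is an integer. We write $\gamma\subset\Omega$ if all its points lie in $\Omega$. Define
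$$d\mu_s=\prod_{u>0}k(\gamma_u-\gamma_{u-1/N})\prod_ud\gamma_u .$$
Let $\mu_s^\circ$ be the corresponding measure on closed paths, for which $\gamma_s=\gamma_0$ and this point is integrated once. Each of these measures is the product of Lebesgue measure for $\gamma_0$ and a rotation invariant measure for the *shape* $\omega=\gamma-\gamma_0$. The shape measures have mass $1$ and $\int p_{s/2}^2$ respectively.

Let $T_s^\Omega(x,y)$ be the density of $(\gamma_0,\gamma_s)$ under $\mu_s$ restricted to $\{\gamma\subset\Omega\}$. These kernels decrease as $N$ increases. For open $\Omega$ they dominate the kernel $p_s^\Omega$ of $P_s^\Omega$. Moreover,
$$T_s^B\downarrow p_s^B\quad\text{a.e. as }N\to\infty .\tag{2.2}$$
Indeed, if $x+X_u\in B$ for all dyadic $u\le s$ but not for all $u\le s$, then $\sup_{u\le s}|x+X_u|^2=1$. This supremum is a strictly convex function of $x$, so its level sets are null. By (2.2), $P_s^B$ preserves symmetric decreasing functions.

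We treat two cases together. In both, a *configuration* is a triple of measurable sets $(D,U,W)$ with $|D|=|B|$.

* **Open case.** A number $v\in(0,|B|]$ is fixed, $U,W\subset D$ and $|U|,|W|\ge v$. The measure $m$ is $\mu_6$ restricted to $\{\gamma_0\in U,\ \gamma_6\in W\}$.
* **Closed case.** The densities are bounded and $m=\mu_6^\circ$. By convention $v=|B|$ and $U=W=U^*=W^*=\mathbb R^n$.

Put
$$F(D,U,W)=m(\gamma\subset D),\qquad \delta=F(B,U^*,W^*)-F(D,U,W)\ge0 .$$
The core of the paper is the following stability estimate, which is uniform in the number of steps.

**Theorem 4.** *There are $c>0$ and $N_0$, depending only on $X$ and $v$, such that $\delta\ge cA(D)^2$ for all $N\ge N_0$ and all configurations.*

In Sections 3–6, constants never depend on $N$, $H$ or the configuration.

## 3. Estimates for paths

### The gain from polarization

For $x,y\in H$ put $q(x,y)=k(x-y)-k(x-\tilde y)\ge0$. Replacing $k$ by $q$ in $\mu_s$ gives a measure $\mu_s^H\le\mu_s$ on paths in $H$. For $\Omega\subset H$, let $Q_s^\Omega\le T_s^\Omega$ be the corresponding symmetric kernel. Let $m^H$ be the measure $m$ of the configuration $(D^H,U^H,W^H)$, restricted to paths in $H$ and with $k$ replaced by $q$.

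**Lemma 5.** *If $f,g\ge0$ are bounded and vanish off $D$, then*
$$\langle f^H,T_6^{D^H}g^H\rangle-\langle f,T_6^Dg\rangle\ge\int_{\{\gamma\subset D^H,\ \gamma\not\subset\tilde D\}}\big[f^H(\gamma_0)g^H(\gamma_6)-f(\gamma_0)g(\gamma_6)1_{\gamma\subset D}\big]\,d\mu_6^H .\tag{3.1}$$
*In both the open and the closed case, with $E_i$ as in (1.2),*
$$F(D^H,U^H,W^H)-F(D,U,W)\ge m^H(\gamma\subset D^H,\ \gamma\text{ meets }E_1\text{ and }E_2).\tag{3.2}$$

*Proof.* Put $\phi_0=f$, $\phi_6=g$ and $\phi_u=1_D$ otherwise. Write each point of a path as $x_u$ or $\tilde x_u$ with $x_u\in H$. A step whose endpoints correspond to $x,y\in H$ has weight
$$k(x-\tilde y)+q(x,y)\,1_{\{\text{the endpoints are on the same side of }\partial H\}}.$$
Expand the product over all steps, and sum over the choices of sides. In each term, the steps at which $q$ was chosen link the times into blocks. A block $I$ lies on one side of $\partial H$, so it contributes the factor
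$$\prod_{u\in I}\phi_u(x_u)+\prod_{u\in I}\phi_u(\tilde x_u).$$
Polarization does not decrease this factor, because $\prod a_u+\prod b_u\le\prod\max(a_u,b_u)+\prod\min(a_u,b_u)$ for nonnegative numbers.

Keep only the increase of the term in which $q$ is chosen at every step, and only on paths contained in $D^H$ but not in $\tilde D$. On those paths the second product vanishes before and after polarization. This proves (3.1). The same argument applies to closed paths, with all $\phi_u=1_D$. A path meeting $E_1$ and $E_2$ lies in neither $\tilde D$ nor $D$, so (3.2) follows. ∎

### The farthest point

Let $Z(\gamma)$ be the point of $\gamma$ of largest modulus. It is unique for almost every path.

Let $\omega\subset\mathbb R^n$ be a finite set. Put $\chi_\omega(z)=1$ if some $y\in\omega$ satisfies
$$2z\cdot(y-y')>|y-y'|^2\quad\text{for all }y'\in\omega\setminus\{y\},\tag{3.3}$$
and $\chi_\omega(z)=0$ otherwise. Condition (3.3) says that $z$ is the unique farthest point of the translate $z-y+\omega$. At most one $y$ satisfies it, and the same $y$ then works for $rz$ with $r\ge1$. Consequently:

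* the map $x\mapsto Z(x+\omega)$ sends Lebesgue measure to $\chi_\omega(z)\,dz$;
* $\chi_\omega\le1$, and $\chi_\omega$ is nondecreasing along rays.

Let $\bar\chi_\omega(r)$ be the mean of $\chi_\omega$ over $\partial B_r$.

**Lemma 6.** *We have $\bar\chi_\omega(r)\ge(1-\operatorname{diam}\omega/r)_+^n$. For $\frac12\le r\le r'\le2$,*
$$0\le\bar\chi_\omega(r')-\bar\chi_\omega(r)\le C_n\sqrt{r'-r}.$$

*Proof.* Let $R(x)=\max_{y\in\omega}|x+y|$ and $V_r=\{R\le r\}$. This set is convex and lies in a ball of radius $r$. It contains a ball of radius $r-\operatorname{diam}\omega$ if that number is positive. Since $|V_r|=\int_{B_r}\chi_\omega\le|B_r|\,\bar\chi_\omega(r)$, the first claim follows.

Since $|\nabla R|=1$ a.e., the coarea formula gives
$$\operatorname{Per}(V_r)=\operatorname{Per}(B_r)\,\bar\chi_\omega(r)\quad\text{for a.e. }r.$$
Let $x\in V_{r'}\setminus V_r$. Let $x_0$ be the point of $V_r$ nearest to $x$, or the minimum point of $R$ if $V_r$ is empty. Then $R(x_0)\ge r$, and $x_0$ minimizes $R$ on the segment $[x_0,x]$. As $R^2-|\cdot|^2$ is convex,
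$$r'^2\ge R(x)^2\ge r^2+|x-x_0|^2 .$$
So $V_{r'}$ lies within distance $\sqrt{r'^2-r^2}$ of $V_r$, or of a single point. Monotonicity of perimeter on convex sets and Steiner's formula give $\operatorname{Per}(V_{r'})\le\operatorname{Per}(V_r)+C_n\sqrt{r'-r}$; here we use $n\ge2$. This proves the second claim for almost all $r,r'$, and monotonicity extends it to all. ∎

**Lemma 7.** *Let $s\in\{3,6\}$ and $\varepsilon>0$. There is $\beta>0$ such that, for all large $N$,*
$$\int_{\{Z\in E\}}\phi(\gamma_u)\,d\mu_s\le\varepsilon|E|$$
*for every time $u$, every measurable $E$, and every $0\le\phi\le1$ with $\|\phi\|_1\le\beta$.*

*Proof.* Put $M=sN$. The density of $Z$ at $z$ under $\phi(\gamma_u)\,d\mu_s$ is a sum over the index $i\in\{0,\dots,M\}$ of the farthest point. The $i$th term is an expectation for two independent walks from $z$, of $i$ and $M-i$ steps. They must stay in $B_{|z|}$, hence in the half-space tangent to this ball at $z$. So the term is at most $\pi_i\pi_{M-i}$.

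Let $J=\theta N$ with $\theta$ small and dyadic. The terms with $|i-uN|\le2J$ sum to at most $C\sqrt\theta$. In each other term, consider the walk that contains $\gamma_u$, and keep its half-space constraint for the first $J$ steps only. At least $J$ free steps follow before $\gamma_u$. So these terms sum to at most
$$2\pi_J\|p_\theta*\phi\|_\infty\sum_{i\le M}\pi_i\le C\theta^{-1/2}\|p_\theta*\phi\|_\infty .$$
Choose $\theta$ first, and then $\beta$ by (2.1). ∎

### Lower bounds

Put $H[\eta]=\{z:\ h(z)\ge\eta,\ 4\eta\le|z|\le2\}$.

**Lemma 8.** *For each $\eta\in(0,\frac18)$ there is $c>0$ such that the following hold for all large $N$, uniformly in $H$.*

(a) *Let $\Omega\subset B_2\cap H$ be open and convex, and let $x,y\in\Omega$ have distance at least $\eta$ from $\partial\Omega$. Then $Q_s^\Omega(x,y)\ge c$ for $\frac18\le s\le6$.*

(b) *If $K\subset B_{2\eta}\cap\{h\ge\eta\}$ and $E\subset H[\eta]$, then*
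$$\mu_1^H(\gamma_0,\gamma_1\in K,\ Z\in E)\ge c|K|^2|E| .$$

Taking $H\supset B_3$ gives the same bounds for $T_s^\Omega$ and $\mu_1$.

*Proof.* Let $X'$ be the admissible process with the same $\sigma$ and with Lévy density $\nu'=(\nu-\nu(\eta/4))_+$. Let $p_t'$ be its densities and $\kappa=\int(\nu-\nu')<\infty$. Since $X$ is the sum of $X'$ and an independent compound Poisson process with symmetric decreasing jump density, $k-e^{-\kappa/N}p'_{1/N}$ is symmetric decreasing. Put
$$k'=e^{-\kappa/N}\big(p'_{1/N}-p'_{1/N}(\eta)\big)_+ .$$
Then $k-k'$ is symmetric decreasing and $k'$ vanishes outside $B_\eta$. Hence
$$q(x,y)\ge k'(x-y)\quad\text{if }h(x),h(y)\ge\eta/2.\tag{3.4}$$
Also
$$\int\big(p'_{1/N}-e^{\kappa/N}k'\big)\le2\,\mathbb P(|X'_{1/N}|>\eta/2)=o(1/N),$$
because $X'$ has no jumps larger than $\eta/4$ [S, Cor. 8.9]. So for $s\le6$, the measure on walks of duration $s$ with step weight $k'$ is, up to $o(1)$ in total variation, $e^{-\kappa s}$ times the law of $X'$ sampled at the times $j/N$.

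We claim that
$$\mathbb P\Big(\sup_{u\le s}|X'_u|<\eta/4,\ |X'_s|>\eta/8\Big)\tag{3.5}$$
is bounded below for $s$ in compact subsets of $(0,\infty)$. It is lower semicontinuous in $s$, so it suffices to show that it is positive. Write $X'=Y+Y'$ with independent symmetric Lévy processes, where $Y'$ is a Brownian motion or a compound Poisson process with jumps uniform in a very small ball. With positive probability $Y'$ stays close to a prescribed straight motion. With positive probability $Y$ stays in any prescribed ball about $0$ up to time $s$, since its killed semigroup on a ball is self-adjoint and strongly continuous, hence never zero. The claim follows.

(a) The $k'$-walk from $0$, killed outside $B_{\eta/4}$, has a symmetric decreasing density. By the claim, this density is bounded below on $B_{\eta/8}$, locally uniformly in the duration. Divide the segment $[x,y]$ into $\lceil64/\eta\rceil$ equal parts, and $[0,s]$ into the same number of nearly equal parts. Apply the density bound on each part, integrating the intermediate positions over balls of radius $\eta/32$ about the division points. All paths so obtained stay within $\eta/2$ of $[x,y]$. They therefore lie in $\Omega$, and (3.4) applies.

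(b) Fix $z\in H[\eta]$ and let $J=N/8$. Let $b_j$ be the mass of the $k'$-walks of $j$ steps from $z$ whose later points all lie in $B_{|z|}\cap(z+B_{\eta/2})$. Then $b_j$ is nonincreasing and $b_j\le\pi_j$.

By (3.5), the shapes with $2J$ steps and diameter less than $\eta/2$ have $k'$-mass at least $c$. Integrate $\chi_\omega(z)$ over these shapes. Rotation invariance and Lemma 6 bound the integral below, and splitting at the farthest point bounds it above:
$$c\le\sum_{i=0}^{2J}b_ib_{2J-i}\le2b_J\sum_{i\le J}\pi_i .$$
Thus $b_J\ge cN^{-1/2}$.

Among the walks counted by $b_J$, those ending in $S=B_{|z|}\setminus B_{|z|-\eta'}$ have mass at most $\pi_{J/2}\|p'_{1/16}*1_S\|_\infty$. By (2.1) for $X'$, this is at most $b_J/2$ for a small fixed $\eta'<\eta/2$. Continue the remaining walks using (a), with parameter $\eta'$ and $\Omega=B_{|z|}\cap H$. It follows that, for $N/4\le i\le3N/4$, the $q$-walks of $i$ steps from $z$ that stay in $\Omega$ and end in $K$ have mass at least $c|K|N^{-1/2}$. Multiply the bounds for $i$ and $N-i$ and sum over $i$. On $\{\gamma_0,\gamma_1\in K\}$, the density of $Z$ at $z$ is then at least $c|K|^2$. ∎

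## 4. Nearly optimal sets, to first order

We now consider sequences of configurations with $N\to\infty$, together with positive numbers $a\to0$. We suppress the index. Limits and the symbols $O$ and $o$ refer to the sequence, and inequalities are meant for all sufficiently late terms.

Fix $\eta\in(0,\frac18)$ with $|B_{2\eta}|\le v$. Let $\hat\mu$ be $\mu_1$ restricted to $\{\gamma_0\in U\cap B_{2\eta},\ \gamma_1\in B_{2\eta}\}$, and let $S_\theta=\{z:||z|-1|<\theta\}$.

**Proposition 9.** *Suppose that $|D\triangle B|=O(a)$ and $\delta=o(a)$. Then:*

1. *$|B_{2\eta}\setminus(U\cap W)|\to0$;*
2. *$\hat\mu(\gamma\subset B,\ \gamma\not\subset D)=O(a)$;*
3. *$|(D\triangle B)\setminus S_\theta|=o(a)$ for every $\theta>0$;*
4. *$\hat\mu(Z\in D,\ |Z|\ge4\eta,\ \gamma\not\subset D)=o(a)$.*

*Proof.* It suffices to prove the assertions along a subsequence of any given subsequence.

**Step 1: the endpoint sets.** In the closed case, assertion 1 is trivial. In the open case we may assume that $|U|\to|B_{r_1}|$, $|W|\to|B_{r_2}|$, and that $1_U\rightharpoonup f$, $1_W\rightharpoonup g$ in $L^2$. Let $\mathcal K$ be the class of pairs of functions between $0$ and $1_B$ with integrals $|B_{r_1}|$ and $|B_{r_2}|$. Then $(f,g)\in\mathcal K$.

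Bound $T_6^D$ above by the same kernel with a fixed coarser time step $1/M$. With this step, $T_6^D\to T_6^B$ in operator norm and $T_6^B$ is compact. To see this, approximate $p_{1/M}$ in $L^1$ by $\min(p_{1/M},L)$ and use Hilbert–Schmidt norms. Pass to the limit along the sequence, and then let $M\to\infty$. By (2.2) and $\delta\to0$,
$$\langle f,P_6^Bg\rangle\ge\langle1_{B_{r_1}},P_6^B1_{B_{r_2}}\rangle .$$
By (1.1) and the bathtub principle, the right side is the maximum over $\mathcal K$. So $(f,g)$ is a maximizer.

Every maximizer $(f,g)$ consists of symmetric decreasing functions. Indeed, let $H\ni0$, so that $B^H=B$ and $(f^H,g^H)\in\mathcal K$. Apply (3.1) with $D=B$; its integrand is nonnegative. Keep the paths with $\gamma_3$ in a fixed small ball inside $H\cap B\setminus\tilde B$, use Lemma 8(a), and let $N\to\infty$. Maximality forces
$$f^H(x)g^H(y)=f(x)g(y)\quad\text{for a.e. }x,y\in B\cap H .$$
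On $H$ we have $f^H\ge f$ and $g^H\ge g$, and neither $f^H$ nor $g^H$ vanishes identically there. Hence $f^H=f$ and $g^H=g$. By the approximation theorem, $f=f^*$ and $g=g^*$.

If $\{0<f<1\}$ had positive measure, maximality would make $P_6^Bg$ constant a.e. on this set. A small nonradial perturbation of $f$ there, with integral zero, would give a nonradial maximizer. So $f=1_{B_{r_1}}$, and likewise $g=1_{B_{r_2}}$. Therefore
$$|U\triangle B_{r_1}|+|W\triangle B_{r_2}|\to0,\tag{4.1}$$
which gives assertion 1.

**Step 2: two comparisons.** By Lemma 8(a), $T_5^{B_{3\eta}}\ge c$ on $B_{2\eta}\times B_{2\eta}$. Continue a path of duration $1$ inside $B_{3\eta}$, to $W\cap B_{2\eta}$ in the open case and to $\gamma_0$ in the closed case. For every set $\Gamma$ of paths this gives
$$\hat\mu(\Gamma)\le C\,m\big(\gamma|_{[0,1]}\in\Gamma,\ \gamma|_{[1,6]}\subset B_{3\eta}\big).\tag{4.2}$$
The rearrangement inequality gives
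$$m(\gamma\subset B)\le F(B,U^*,W^*)=m(\gamma\subset D)+\delta.\tag{4.3}$$

Let $w$ be the density of $Z$ under $m$. Since $\chi_\omega\le1$, we have $w\le C$. By Lemma 8(b) with $K=U\cap B_{2\eta}$ and by (4.2), $w\ge c$ a.e. on $S_{1/2}$. By (4.3),
$$m(\gamma\subset B,\ \gamma\not\subset D)\le\delta+m(\gamma\subset D,\ \gamma\not\subset B)\le\delta+m(Z\in D\setminus B)=O(a).$$
With (4.2) this proves assertion 2.

**Step 3: deep holes are negligible.** We show that for fixed $\theta\in(0,1)$,
$$|B_{1-\theta}\setminus D|=o(a).\tag{4.4}$$
Let $G=B_{1-\theta}\setminus D$, and fix $L$ distinct dyadic times $u_j\in[\frac14,\frac34]$. By Lemma 8(a), each event $\{\gamma\subset B,\ \gamma_{u_j}\in G\}$ has $\hat\mu$-measure at least $c|G|$, with $c$ independent of $L$. The intersection of two of them has measure at most $|G|\,\|p_{|u_i-u_j|}*1_G\|_\infty=o(1)|G|$. Bonferroni's inequality and assertion 2 give $(cL-o(1))|G|\le Ca$. Since $L$ is arbitrary, (4.4) follows.

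**Step 4: distant parts of $D$ carry few paths.** We show that for fixed $\theta>0$,
$$m(\gamma\subset D,\ |Z|\ge1+\theta)=o(a).\tag{4.5}$$
In the open case $m\le\mu_6$. In the closed case $Z$ lies on one of the two halves of the path, and the other half has weight at most $\|p_3\|_\infty$. So it suffices to prove (4.5) for $\mu_s$ with $s\in\{3,6\}$.

Let $L$ be a power of $2$. Call a shape *bad* if one of its points has distance at least $\theta$ from all the points $\omega_{j/L}$, $0\le j\le sL$. The range of $X$ on $[0,s]$ is bounded, and the values at dyadic times are dense in it. So the bad shapes have probability at most $\varepsilon_L$, where $\varepsilon_L\to0$ as $L\to\infty$, uniformly in $N\ge L$.

On the event in (4.5) we have $Z\in D\setminus B$. Since $\chi_\omega\le1$, bad shapes contribute at most $\varepsilon_L|D\setminus B|$. For any other shape, some $\gamma_{j/L}$ lies in $D\setminus B$. For fixed $L$ these paths contribute $o(a)$, by Lemma 7 with $\phi=1_{D\setminus B}$ and $E=D\setminus B$. Letting $L\to\infty$ proves (4.5).

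**Step 5: $w$ is nearly constant near the sphere.** We show that for every $\varepsilon>0$ there is $\theta>0$ such that the essential oscillation of $w$ on $S_\theta$ is eventually at most $\varepsilon$.

In the closed case, $w(z)$ is the integral of $\bar\chi_\omega(|z|)$ over all shapes, so this follows from Lemma 6.

In the open case, choose radial Lipschitz functions $\phi_1,\phi_2$ with values in $[0,1]$ that are close in $L^1$ to $1_{B_{r_1}}$ and $1_{B_{r_2}}$. By (4.1) and Lemma 7, replacing $1_U(\gamma_0)1_W(\gamma_6)$ by $\phi_1(\gamma_0)\phi_2(\gamma_6)$ changes $w$ by at most $\varepsilon/4$ in $L^\infty$. The new density is the radial function
$$z\mapsto\mathbb E\big[\chi_\omega(z)\,\phi_1(z-y)\,\phi_2(z-y+\omega_6)\big],$$
where $y$ is the point in (3.3). As $z$ moves outward along a ray, $\chi_\omega$ is nondecreasing and $y$ does not change. By Lemma 6, the values at radii $r<r'$ in $[\frac12,2]$ differ by at most $C\sqrt{r'-r}$, with $C$ depending on $\phi_1,\phi_2$. The claim follows.

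**Step 6: conclusion.** Let $\theta\to0$ along the sequence so slowly that (4.4) and (4.5) still hold. By Steps 2 and 5, $w=\Lambda+o(1)$ uniformly a.e. on $S_\theta$, for some numbers $\Lambda\in[c,C]$.

Put $D_\theta=D\cap B_{1+\theta}$. The set $D_\theta\triangle B$ has measure $O(a)$, and by (4.4) all but $o(a)$ of it lies in $S_\theta$. Since $|D|=|B|$,
$$m(Z\in D_\theta)-m(Z\in B)=\Lambda(|D_\theta|-|B|)+o(a)=-\Lambda|D\setminus D_\theta|+o(a).$$
The events $\{Z\in B\}$ and $\{\gamma\subset B\}$ coincide. So (4.5) and (4.3) give
$$m(Z\in D_\theta,\ \gamma\subset D)=m(\gamma\subset D)-o(a)\ge m(Z\in B)-o(a).$$
Subtracting, we obtain
$$m(Z\in D_\theta,\ \gamma\not\subset D)+\Lambda|D\setminus D_\theta|=o(a).$$
Together with (4.4), this proves assertion 3. Since $w\le C$, it also gives $m(Z\in D,\ \gamma\not\subset D)=o(a)$. A continuation inside $B_{3\eta}$ does not change $Z$ when $|Z|\ge4\eta$, so (4.2) gives assertion 4. ∎

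## 5. The gain is a product

**Proposition 10.** *Consider a sequence of configurations and half-spaces $H$, with $N\to\infty$ and $a\to0$. Suppose that $|D^H\triangle B|=O(a)$ and $\delta=o(a^2)$. Then, for every $\eta>0$,*
$$\min_{i=1,2}|E_i\cap H[\eta]|=o(a).$$

*Proof.* We may take $\eta$ as small as in Section 4. By Lemma 5 the deficit of $(D^H,U^H,W^H)$ is at most $\delta$. So Proposition 9 applies to this configuration.

At least half of $D^H$ lies in $H$, so $\operatorname{dist}(0,H)\to0$. Hence $K_0=B_{2\eta}\cap\{h\ge\eta\}$ has measure at least $c$. By Lemma 8(a), $Q_1^{B\cap H}\ge c_0>0$ on $K_0\times K_0$. Put $\Omega=D^H\cap H$. By assertion 2 of Proposition 9 and $\mu_1^H\le\mu_1$,
$$\int_{K_0\cap U^H}\int_{K_0}\big(Q_1^{B\cap H}-Q_1^{B\cap\Omega}\big)(x,y)\,dy\,dx\to0 .$$
Let $K$ be the set of $x\in K_0\cap U^H\cap W^H$ for which $Q_1^\Omega(x,\cdot)\ge c_0/2$ on at least two thirds of $K_0$. By the last display and assertion 1, $|K_0\setminus K|\to0$. Two subsets that each fill two thirds of $K_0$ overlap in at least one third. Since $Q_1^\Omega$ is symmetric, this gives
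$$Q_2^\Omega\ge c\quad\text{on }K\times K.\tag{5.1}$$

Let $\Gamma_i$ be the set of paths of duration $1$ in $\Omega$ with both endpoints in $K$ and with $Z\in E_i\cap H[\eta]$. Since $E_i\subset D^H$, Lemma 8(b) and assertion 4 give
$$\mu_1^H(\Gamma_i)\ge c\,|E_i\cap H[\eta]|-o(a).\tag{5.2}$$

Now join four pieces:

* on $[0,1]$, a path of $\Gamma_1$;
* on $[1,3]$, a connecting path in $\Omega$;
* on $[3,4]$, a path of $\Gamma_2$;
* on $[4,6]$, a path in $\Omega$ that ends in $K$ (open case) or at $\gamma_0$ (closed case).

The resulting path lies in $D^H$ and meets both $E_1$ and $E_2$. By (3.2) and (5.1),
$$\delta\ge F(D^H,U^H,W^H)-F(D,U,W)\ge c\,\mu_1^H(\Gamma_1)\,\mu_1^H(\Gamma_2).$$
Thus $\min_i\mu_1^H(\Gamma_i)=o(a)$, and (5.2) finishes the proof. ∎

## 6. Proof of Theorem 4

It remains to find a half-space for which both sets (1.2) are large. We write $E_i(G)$ for these sets when $D$ is replaced by $G$.

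**Lemma 11.** *There are $c,C>0$, depending only on $n$, with the following property. Let $B_{1/2}\subset G\subset B_{3/2}$ and $|G|=|B|$. Suppose that $G$ has barycentre $0$ and $b=|G\setminus B|>0$. Then there is a half-space $H\ni0$ with $h(0)\le Cb$ and*
$$|E_i(G)\cap\{h\ge c\}|\ge cb,\qquad i=1,2 .$$

*Proof.* Let $L=C_0b$, with $C_0=C_0(n)$ so large that every shell $\{r<|z|<r+L\}$ with $r\ge\frac12$ has measure at least $2b$. Consider
$$\mathcal P=\{(x,y):\ x\notin G,\ y\in G,\ 0<|y|-|x|<2L\}.$$
We claim that $|\mathcal P|\ge b^2/4$. There are three cases.

* At least half of $G\setminus B$ lies in $\{|y|\ge1+L\}$. For each such $y$, the shell $\{|y|-L<|x|<|y|\}$ lies outside $B$, so its part outside $G$ has measure at least $b$.
* At least half of $B\setminus G$ lies in $\{|x|\le1-L\}$. For each such $x$, the shell $\{|x|<|y|<|x|+L\}$ lies in $B$, so its part in $G$ has measure at least $b$.
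* Otherwise, at least half of each of $B\setminus G$ and $G\setminus B$ lies within distance $L$ of $\partial B$. The product of these two parts is contained in $\mathcal P$.

This proves the claim.

Every pair in $\mathcal P$ has $x\in B\setminus G$ or $y\in G\setminus B$. So the pairs with $|x-y|<\theta$ have measure at most $CbL\theta^{n-1}$. Since $n\ge2$, we can fix $\theta=\theta(n)$ so that this is at most $b^2/8$.

For each remaining pair, let $H=\{z\cdot e<\rho\}$ be the half-space of points nearer to $x$ than to $y$. Thus
$$e=\frac{y-x}{|y-x|},\qquad \rho=\frac{|y|^2-|x|^2}{2|y-x|}\in\Big(0,\frac{3L}\theta\Big).$$
Then $y=\tilde x$ and $x\in E_2(G)$. Polar coordinates about $x$ give $dy=2^nh(x)^{n-1}\,d\rho\,de$. Therefore
$$\frac{b^2}8\le\int_{S^{n-1}}\int_0^{3L/\theta}\int_{E_2(G)}2^nh(x)^{n-1}\,dx\,d\rho\,de .$$
Since $h\le\frac32$ on $E_2(G)$, some $H$ with $0<\rho\le Cb$ satisfies $\int_{E_2(G)}h\ge c_1b$. For this $H$, the barycentre condition gives
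$$\int_{E_1(G)}h-\int_{E_2(G)}h=\int_G(\rho-z\cdot e)\,dz=\rho|G|>0 .$$
So $\int_{E_i(G)}h\ge c_1b$ for both $i$. On these sets $h\le3$, and $|E_i(G)|\le4b+|B\triangle\tilde B|\le C_1b$. The points with $h<c_1/(2C_1)$ contribute at most $c_1b/2$ to each integral, and the lemma follows. ∎

*Proof of Theorem 4.* If the theorem fails, there is a sequence of configurations with
$$N\to\infty,\qquad A(D)>0,\qquad \delta=o(A(D)^2).\tag{6.1}$$

**Small asymmetry.** We first show that no sequence satisfying (6.1) has $a:=A(D)\to0$. Suppose one does, and translate so that $|D\triangle B|=O(a)$.

By assertion 3 of Proposition 9, we can change $D$ on a set of measure $o(a)$ to obtain $G$ with $B_{3/4}\subset G\subset B_{5/4}$ and $|G|=|B|$. The barycentre $x_0$ of $G$ is $O(a)$. Hence $|G\setminus(x_0+B)|\le Ca$, and this measure is at least $ca$ by the definition of $A(D)$.

Apply Lemma 11 to $G-x_0$ and translate back. We obtain $H\ni x_0$ whose boundary passes within $O(a)$ of $0$. The sets $E_i(G)$ then lie in $\{\frac12\le|z|\le2\}$, and they differ from $E_i(D)$ by sets of measure $o(a)$. So for a fixed $\eta>0$,
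$$|E_i(D)\cap H[\eta]|\ge ca,\qquad i=1,2 .$$
Polarization in $H$ fixes $x_0+B$ and is an $L^1$ contraction, so $|D^H\triangle B|=O(a)$. This contradicts Proposition 10.

**Large asymmetry.** Thus every sequence satisfying (6.1) has $\liminf A(D)>0$. Take such a sequence. Since $\delta\to0$, we can choose $a\to0$ with $\delta=o(a^2)$.

By the approximation theorem, finitely many polarizations bring the asymmetry of $D$ below $a$. Apply them to the whole configuration, and stop just before the asymmetry first drops below $a$. Rename this configuration $(D,U,W)$, and let $H$ be the next half-space. Polarization does not increase the deficit, so
$$A(D^H)<a\le A(D),\qquad \delta=o(a^2).$$
The new sequence satisfies (6.1), so again $\liminf A(D)>0$.

Translate so that $|D^H\triangle B|=O(a)$. We have $|D\triangle D^H|=2|E_2|$ and $|\tilde D\triangle D^H|=2|E_1|$. Hence
$$2|E_i|\ge|B|\,\big(A(D)-A(D^H)\big),\qquad i=1,2,$$
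and the right side is bounded away from $0$. Since $E_i\subset D^H\cap H$, we also have $|E_i\setminus H[\eta]|\le C\eta+o(1)$. For small $\eta$ this contradicts Proposition 10. ∎

## 7. Proofs of the main results

*Proof of Theorem 2.* In the closed case,
$$\operatorname{Tr}P_6^D=\iint(p_3^D)^2\le\iint(T_3^D)^2=\mu_6^\circ(\gamma\subset D).$$
For $D=B$ the right side tends to the left side as $N\to\infty$, by (2.2) and bounded convergence. Apply Theorem 4 and rescale time. ∎

*Proof of Theorem 1.* Fix $0<3t_0\le t_1$ and let $t\in[3t_0,t_1]$. Write $t=t_0+2s$, so that $t_0\le s\le t_1$. Normalize $\|f\|_1=\|g\|_1=1$. Put $2\beta=|B|^{-1}\int_BP_{t_1}^B1>0$. Choose $v\in(0,|B|)$ so that $\int_Ep_{t_0}\le\beta$ whenever $|E|\le v$.

By Theorem 4, (2.2) and a rescaling of time,
$$\langle1_U,P_{t_0}^D1_W\rangle+cA(D)^2\le\langle1_{U^*},P_{t_0}^B1_{W^*}\rangle$$
for $U,W\subset D$ of measure at least $v$. For smaller sets we have (1.1). Let $\ell(\phi)$ be the length of the set of levels $r>0$ with $|\{\phi>r\}|\ge v$. The layer cake formula gives, for all $f_1,g_1\ge0$ on $D$,
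$$\langle f_1,P_{t_0}^Dg_1\rangle+cA(D)^2\,\ell(f_1)\,\ell(g_1)\le\langle f_1^*,P_{t_0}^Bg_1^*\rangle.\tag{7.1}$$

For any $0\le\phi\in L^1(D)$, inequality (1.1) gives
$$\langle P_s^Df,\phi\rangle\le\langle P_s^Bf^*,\phi^*\rangle=\langle f_1,\phi\rangle,\tag{7.2}$$
where $f_1$ is a function on $D$ with $f_1^*=P_s^Bf^*$, arranged in the same order as $\phi$. Apply this to $f$ and then to $g$. We obtain
$$\langle f,P_t^Dg\rangle\le\langle f_1,P_{t_0}^Dg_1\rangle,\qquad f_1^*=P_s^Bf^*,\quad g_1^*=P_s^Bg^* .$$
The right side of (7.1) is then $\langle f^*,P_t^Bg^*\rangle$.

It remains to bound $\ell$ from below. Both $f^*$ and $P_s^B1$ are symmetric decreasing, so Chebyshev's integral inequality gives $\int f_1^*=\langle f^*,P_s^B1\rangle\ge2\beta$. Since $f_1^*\le p_s*f^*$, the integral of $f_1^*$ over the centred ball of volume $v$ is at most $\beta$. Outside that ball, $f_1^*\le\ell(f_1)$. Hence $\ell(f_1)\ge\beta/|B|$, and the same holds for $g_1$. ∎

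*Proof of Corollary 3.* Write $A=A(D)$.

(a) For the heat content take $f=g=1_D$. For the pointwise bound, note that $P_t^D1$ is continuous in $D$, as the locally uniform limit of $p_s*P_{t-s}^D1$ when $s\to0$. Take $g=1_D$, and let $f$ be the uniform probability density on a ball shrinking to $x$. Then use $\langle f^*,P_t^B1\rangle\le\mathbb P^0(\tau_B>t)$.

(b) Integrate (a) against $pt^{p-1}dt$, using a uniform constant on $[1,2]$.

(c) Fix any $t>0$. Since $A\le2$, we may assume $\lambda(D)\le\lambda(B)+1$. Choose $f\ge0$ with $\|f\|_2=1$ and $\langle f,P_t^Df\rangle$ arbitrarily close to $e^{-t\lambda(D)}$. For every $L$,
$$\langle f,P_t^Df\rangle\le\|(p_t-L)_+\|_1+L\|f\|_1^2,$$
so $\|f\|_1\ge c$. Theorem 1 now gives $e^{-t\lambda(D)}+cA^2\le e^{-t\lambda(B)}$, which implies (c).

(d) Integrate Theorem 1 in $t$. For $g\ge0$ on $D$,
$$\big\langle G_Df+cA^2\|f\|_1,\ g\big\rangle\le\langle G_Bf^*,g^*\rangle\le\|G_Bf^*\|_p\|g\|_{p'} .$$
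Duality gives the first inequality. For the second, take $f=1_D$ and use $u_D\le\|u_B\|_\infty<\infty$, which gives $u_D+cA^2\ge(1+cA^2/\|u_B\|_\infty)\,u_D$.

(e) Since $\langle f^*,P_1^Bg^*\rangle\le\|p_1\|_\infty\|f\|_1\|g\|_1$, Theorem 1 gives the claim for $t=1$. So (7.2) holds for $s=1$ with an extra factor $e^{-cA^2}$ on the right. Apply this $\lfloor t\rfloor$ times, and use (1.1) for the remaining time. The pointwise bound follows as in (a). ∎

## 8. The exponent is optimal

Write $\psi(\xi)=\Psi(|\xi|)$, and suppose that
$$r|\Psi'(r)|+r^2|\Psi''(r)|\le C\,\Psi(r).\tag{8.1}$$
This holds for subordinate Brownian motions, where $\Psi(r)$ is a Bernstein function of $r^2$. It also holds for every admissible process if $n\ge3$. Indeed, $\nu$ is a superposition of indicators of balls. The exponent belonging to $1_{B_1}$ is comparable to $\min(r^2,1)$, and its first two derivatives are $O(r^{-(n+1)/2})$ at infinity.

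Let $M=\operatorname{diag}(e^\varepsilon,e^{-\varepsilon},1,\dots,1)$ and $D_\varepsilon=M^{-1}B$. Then $|D_\varepsilon|=|B|$ and $A(D_\varepsilon)\asymp\varepsilon$. For unit vectors $\zeta$ we have $|M\zeta|=1+\varepsilon(\zeta_1^2-\zeta_2^2)+O(\varepsilon^2)$. By (8.1), the mean of $\psi(M\xi)$ over $|\xi|=r$ is therefore at most $(1+C\varepsilon^2)\Psi(r)$.

Let $(\varphi_j)$ be an orthonormal basis of eigenfunctions for $B$, with eigenvalues $\lambda_j$. The functions $\varphi_j\circ M$ form an orthonormal basis of $L^2(D_\varepsilon)$. They lie in the form domain and have energies $\lambda_j'=\int\psi(M\xi)|\hat\varphi_j(\xi)|^2d\xi$, where the Fourier transform is unitary. The sum of $|\hat\varphi_j|^2$ over one eigenspace is radial. So the average of $\lambda_j'$ over that eigenspace is at most $(1+C\varepsilon^2)\lambda_j$. Hence
$$\lambda(D_\varepsilon)\le(1+C\varepsilon^2)\lambda(B).$$
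If the densities are bounded, Jensen's inequality also gives
$$\operatorname{Tr}P_t^{D_\varepsilon}\ge\sum_je^{-t\lambda_j'}\ge\operatorname{Tr}P^B_{(1+C\varepsilon^2)t}=\operatorname{Tr}P_t^B-O(\varepsilon^2).$$

So the exponent $2$ cannot be lowered in Corollary 3(c), or in Theorem 2 for any $t$. The proof of (c) works with any fixed time and any exponent, so it cannot be lowered in Theorem 1 for any $t$ either.
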